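\documentclass[10pt]{amsart}

\usepackage{mathtools, amssymb, amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\DeclareMathOperator{\her}{her}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cel}{cel}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\spec}{sp}
\newcommand{\T}{\mathbb T}

\title[The Tarski problem for pure $C^*$-algebras]{Exponential rank and the Tarski problem for pure $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
	In a unital pure $C^*$-algebra, every unitary with trivial $K_1$-class is a limit of products of two exponentials, and of single exponentials if the algebra is simple. When quasitraces are traces, its exponential length exceeds the size of its determinant by at most $2\pi$. Both bounds are sharp. We use this to compute the $K_1$-group of ultraproducts of unital pure $C^*$-algebras. As an application, two elementarily equivalent unital pure $C^*$-algebras with finitely generated $K_1$-groups have isomorphic $K_1$-groups. No simplicity, exactness, or hypothesis on traces is needed for this.
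\end{abstract}

\maketitle

\section{Introduction}

Tarski asked whether the first-order theory of a non-abelian free group remembers its rank. It does not, by the theorems of Sela (\cite{Sela}) and Kharlampovich--Myasnikov (\cite{KM}). For reduced group $C^*$-algebras the answer is different. Kunnawalkam Elayavalli and Schafhauser proved in \cite{KES} that $C^*_r(F_m)$ and $C^*_r(F_n)$ are elementarily equivalent (that is, have isomorphic ultrapowers) only when $m = n$. They recover the rank from $K_1(C^*_r(F_n)) \cong \mathbb Z^n$ (\cite{PV}) by showing that $K_1$ commutes with ultraproducts of unital, simple $C^*$-algebras with unique trace and strict comparison.

In this paper we remove simplicity and all assumptions on the traces. The natural setting is Winter's class of \emph{pure} $C^*$-algebras, those whose Cuntz semigroup is almost unperforated and almost divisible (\cite{Winter, APTV}). It contains all $\mathcal Z$-stable $C^*$-algebras (\cite{Rordam04, Winter}) and all purely infinite $C^*$-algebras in the sense of \cite{KR}. By a recent theorem of Thiel (\cite{Thiel}), it also contains every unital, simple, infinite-dimensional $C^*$-algebra with strict comparison by traces. The algebras $C^*_r(F_n)$, $n \geq 2$, are examples by \cite{AGKEP}.

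\begin{theorem}\label{thm:tarski}
	Let $A$ and $B$ be unital pure $C^*$-algebras. Suppose that $A$ and $B$ are elementarily equivalent, or that their unitary groups are elementarily equivalent as abstract groups. Then $K_1(A)/mK_1(A)$ and $K_1(B)/mK_1(B)$ are elementarily equivalent for every integer $m \geq 1$. If $K_1(A)$ and $K_1(B)$ are finitely generated, then they are isomorphic.
\end{theorem}

Besides recovering the theorem of \cite{KES}, this distinguishes the algebras $C^*(F_n) \otimes \mathcal Z$ from one another, where $C^*(F_n)$ is the full group $C^*$-algebra. For fixed $d \geq 1$, it also distinguishes the algebras $C^*_r(F_n \times \mathbb Z^d)$, $n \geq 2$, which are pure by \cite{SV} and have $K_1$-group of rank $2^{d-1}(n+1)$. None of these algebras is simple.

As in \cite{KES}, the proof goes through the natural homomorphism
\begin{equation}\label{eq:bareta}
	\bar\eta \colon K_1(A_\omega) \rightarrow K_1(A)_\omega
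\end{equation}
from the $K_1$-group of an ultrapower to the ultrapower of the $K_1$-group. Once $A$ has more than one trace, $\bar\eta$ can fail to be injective, even for $A = C([0,1]) \otimes \mathcal Z$. The obstruction is the de la Harpe--Skandalis determinant. It assigns to a unitary $u$ with $[u]_1 = 0$ a continuous affine function $\Delta(u)$ on the trace space, defined modulo the closure of $2\pi$ times the image of $K_0(A)$. We write $|\Delta(u)|$ for the quotient norm of $\Delta(u)$; see Section~\ref{sec:det}. It vanishes on the closed commutator subgroup of $U^0(A)$, the identity component of the unitary group. We will see that the kernel of $\bar\eta$ is always divisible, and that it is accounted for entirely by the determinant when quasitraces are traces (Theorem~\ref{thm:product} and Corollary~\ref{cor:ultraproduct}).

The main technical result of \cite{KES} says that if $A$ is unital and simple with unique trace and strict comparison, and $[u]_1 = 0$, then $u \oplus 1_A$ is a limit in $M_2(A)$ of products $e^{ih}e^{ik}$ with $\|h\|, \|k\| \leq \pi$. Theorem~\ref{thm:tarski} rests on the following strengthening.

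\begin{theorem}\label{thm:main}
	Let $A$ be a unital pure $C^*$-algebra, let $u \in A$ be a unitary with $[u]_1 = 0 \in K_1(A)$, and let $\epsilon > 0$.
	\begin{enumerate}
		\item There are self-adjoint $h, k \in A$ with $\|k\| \leq \pi$ and $\|u - e^{ih}e^{ik}\| < \epsilon$. If all quasitraces on $A$ are traces, one can arrange $\|h\| \leq \pi + |\Delta(u)|$.
		\item If $A$ is simple, there is a self-adjoint $h \in A$ with $\|u - e^{ih}\| < \epsilon$. One can arrange $\|h\| \leq 2\pi + |\Delta(u)|$ if all quasitraces on $A$ are traces, and $\|h\| \leq 2\pi$ if $A$ has a unique quasitrace.
	\end{enumerate}
\end{theorem}

Thus unital pure $C^*$-algebras have exponential rank at most $2 + \epsilon$, and the simple ones have exponential rank at most $1 + \epsilon$. They are also $K_1$-bijective (Corollary~\ref{cor:bijective}). Quasitraces are traces if $A$ is exact (\cite{Haagerup}) or has strict comparison by traces (\cite[Theorem~3.6]{NR}). So the last clause of Theorem~\ref{thm:main} contains the result of \cite{KES} just quoted, with no matrix amplification. One exponential does not suffice in (1), and the constant $2\pi$ cannot be lowered (Remark~\ref{rem:sharp}). Some regularity hypothesis is necessary, since Toms has constructed a simple, unital AH algebra which is not $K_1$-injective (\cite{Toms}).

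Several cases of Theorem~\ref{thm:main} were known. Phillips treated simple purely infinite algebras in \cite{Phillips94} and $\mathcal O_\infty$-stable algebras in \cite{Phillips02}. Lin treated a large class of simple $\mathcal Z$-stable algebras in \cite{Lin14}. The closest earlier result is that of Elliott, Li, and Niu (\cite[Section~11]{ELN}). Using Szab\'o's $KK$-uniqueness theorem (\cite{Szabo}), they obtain (2) for separable, exact, simple algebras with unique trace and strict comparison. As for $K_1$-bijectivity, for simple finite pure algebras it follows from Lin's stable rank one theorem (\cite{Lin25}). Evington, Hua, Schafhauser, Seth, Tikuisis, and White (\cite{EHSSTW}) prove the stronger property of $K$-stability for unital algebras with strict comparison by bounded traces and almost divisible unit. To our knowledge, finiteness of the exponential rank was not previously known for general simple pure algebras, nor for general non-simple $\mathcal Z$-stable algebras.

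The outline of our proof is that of \cite{KES}, which builds on the trace-kernel methods of \cite{Schafhauser, CGSTW}. One finds a logarithm in the quotient $A_\omega / J_A$ by the trace-kernel ideal, adjusts it so that an obstruction in $K_1(J_A)$ vanishes, and applies the stable uniqueness theorem of Dadarlat and Eilers. Three new difficulties arise.

First, the quotient is no longer a von Neumann algebra. We replace Borel functional calculus by a perturbation which makes the spectral measure of an arc small for all quasitraces at once (Lemma~\ref{lem:thin}). This is a form of the small boundary property of Elliott and Niu (\cite{EN}). It shows that the quotient has real rank zero; results of this kind for traces appear in \cite{EHSSTW}. Second, $J_A$ need not be separably stable, so the absorption arguments of \cite{KES} do not apply. We instead stabilize by scalars only, and move these scalars into hereditary subalgebras of $A$ on which the unitary is already scalar (Lemma~\ref{lem:unique}). This also removes the matrix amplification, without appealing to \cite{Szabo}. Third, in a non-simple algebra the spectrum of $u$ can degenerate in quotients. Lemma~\ref{lem:eigen} provides a full hereditary subalgebra on which $u$ is a direct sum of scalars, and the second exponential serves to spread these scalars around the circle.

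\section{Preliminaries}

Until Section~\ref{sec:tarski}, $\omega$ is a free ultrafilter on $\mathbb N$, and $A_\omega$ is the norm ultrapower of a unital $C^*$-algebra $A$. We regard $A$ as a subalgebra of $A_\omega$. For $b \geq 0$, $\her(b)$ is the hereditary subalgebra generated by $b$. We write $\Omega_n$ for the group of $n$th roots of unity and put $\T_\sigma = \{e^{it} : |t| \leq \sigma\}$.

If $u$ is a unitary, $c \geq 0$, and $uc = \lambda c$ with $\lambda \in \T$, we call $c$ an \emph{eigenelement} of $u$ with eigenvalue $\lambda$. In that case $f(u)x = xf(u) = f(\lambda)x$ for all $x \in \her(c)$ and $f \in C(\T)$. Eigenelements with different eigenvalues are orthogonal.

\subsection{Comparison and divisibility}

For $x \in A \otimes \mathcal K$, let $[x]$ be the Cuntz class of $x^*x$. Then $[x^*] = [x]$, $[x + y] \leq [x] + [y]$, and $[xy]$ is dominated by both $[x]$ and $[y]$. The algebra $A$ is \emph{pure} if, for all $n \geq 1$ and all positive $a, b \in A \otimes \mathcal K$,
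\begin{itemize}
	\item $(n+1)[a] \leq n[b]$ implies $[a] \leq [b]$, and
	\item for each $\epsilon > 0$ there is $c$ with $n[c] \leq [b]$ and $[(b - \epsilon)_+] \leq (n+1)[c]$.
\end{itemize}
Matrix algebras over pure algebras are pure.

Let $QT(A)$ be the compact, possibly empty, space of normalized $2$-quasitraces on $A$ (\cite{BH}), and let $T(A) \subseteq QT(A)$ be the tracial states. Quasitraces are extended to matrices without normalizing. They are monotone and contractive on the self-adjoint part of $A$, and linear on commutative subalgebras. The dimension function $d_\tau(x) = \lim_n \tau((x^*x)^{1/n})$ is additive and monotone on Cuntz classes. We put
\[
	\rk(x) = \sup_{\tau \in QT(A)} d_\tau(x),
\]
with $\sup \emptyset = 0$. For a unitary $u \in A$, let $\mu_{\tau,u}$ be the probability measure on $\T$ with $\tau(f(u)) = \int f \, d\mu_{\tau,u}$. Then $d_\tau(f(u)) = \mu_{\tau,u}(\{f \neq 0\})$.

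An element is \emph{full} if it lies in no proper closed ideal. If $b \in A_+$ is full, then $(b - \delta)_+$ is full for small $\delta > 0$, and $d_\tau(b)$ is bounded below by a positive constant independent of $\tau$.

We will use two standard facts. If $A$ is unital and pure, $a, b \in M_d(A)_+$, and $b$ is full, then
\begin{equation}\label{eq:comparison}
	d_\tau(a) < d_\tau(b) \text{ for all } \tau \in QT(A) \quad \Longrightarrow \quad [a] \leq [b];
\end{equation}
see \cite[Proposition~6.2]{ERS}. In any $C^*$-algebra, if $a, b \geq 0$, $[a] \leq [b]$, and $\epsilon > 0$, then there is $x$ with
\begin{equation}\label{eq:transport}
	x^*x = (a - \epsilon)_+ \quad \text{and} \quad xx^* \in \her(b);
\end{equation}
see \cite[Proposition~2.7]{KR}. If $s$ is the polar part of $x$ in the bidual, then $y \mapsto sys^*$ is an isomorphism $\her(x^*x) \rightarrow \her(xx^*)$ which preserves Cuntz classes.

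\begin{lemma}\label{lem:divide}
	Let $A$ be pure, $b \in A_+$, $\epsilon > 0$, and $n \geq 1$. There are mutually orthogonal, Cuntz equivalent positive contractions $z_1, \ldots, z_n \in \her(b)$ and positive contractions $w_1, \ldots, w_n$ such that $z_jw_j = w_j$ and $[(b - \epsilon)_+] \leq (n+1)[w_j]$ for all $j$. In particular, $n[z_j] \leq [b]$.
\end{lemma}

\begin{proof}
	Choose $c \geq 0$ with $n[c] \leq [b]$ and $[(b - \epsilon/2)_+] \leq (n+1)[c]$. Then choose $\delta > 0$ with $[(b - \epsilon)_+] \leq (n+1)[(c - 2\delta)_+]$. By \eqref{eq:transport}, the summands of $(c - \delta)_+^{\oplus n}$ can be moved to orthogonal elements $c_1, \ldots, c_n \in \her(b)$. Take $z_j = \min(c_j/\delta, 1)$ and $w_j = \min((c_j - \delta)_+, 1)$.
\end{proof}

\subsection{Paths of unitaries and the determinant}\label{sec:det}

Let $\widetilde U(A)$ be the direct limit of the universal covering groups of the groups $U^0(M_d(A))$. Its elements are homotopy classes, with fixed endpoints, of paths of unitary matrices starting at $1$. For self-adjoint $h$, let $\Exp(h)$ be the class of the path $(e^{ith})_{0 \leq t \leq 1}$. If $h$ and $k$ commute, then $\Exp(h + k) = \Exp(h)\Exp(k)$.

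The loops form a central subgroup of $\widetilde U(A)$. By Bott periodicity we identify it with $K_0(A)$, written additively, so that $\Exp(2\pi p) = [p]_0$ for projections $p$. For a self-adjoint $P$ with spectrum in $\mathbb Z$, we write $[P]_0 = \Exp(2\pi P)$. Each $\tau \in QT(A)$ induces a homomorphism $K_0(A) \rightarrow \mathbb R$, also denoted $\tau$, and $\tau([P]_0) = \tau(P)$.

\begin{lemma}\label{lem:lift}
	Let $q \colon E \rightarrow E/J$ be a quotient map with $E$ unital. Suppose $\gamma \in \widetilde U(E)$ ends at a unitary $v \in E$ and $q(\gamma)$ is trivial. Then $v \in 1 + J$ and $[v]_1 = 0 \in K_1(J)$.
\end{lemma}

\begin{proof}
	For large $d$, the loop $q(\gamma)$ is null-homotopic in $U(M_d(E/J))$. Lift the null-homotopy to a map of the square into $U(M_d(E))$ which equals $\gamma$ on one side. The other three sides join $1$ to $v \oplus 1_{d-1}$ through unitaries in $1 + M_d(J)$.
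\end{proof}

By \cite{dlHS}, there is a homomorphism $\widetilde\Delta \colon \widetilde U(A) \rightarrow \Aff T(A)$ given on smooth paths by
\[
	\widetilde\Delta(\gamma)(\tau) = \frac1i \int_0^1 \tau(\gamma'(t)\gamma(t)^*) \, dt.
\]
It sends $\Exp(h)$ to $\tau \mapsto \tau(h)$ and $\xi \in K_0(A)$ to $\tau \mapsto 2\pi\tau(\xi)$. Put
\[
	G(A) = \Aff T(A) \big/ \overline{\widetilde\Delta(K_0(A))},
\]
with $G(A) = 0$ if $T(A) = \emptyset$, and let $|\cdot|$ be the quotient of the supremum norm. For a unitary matrix $u$ with $[u]_1 = 0$, the \emph{determinant} $\Delta(u) \in G(A)$ is the class of $\widetilde\Delta(\gamma)$ for any $\gamma \in \widetilde U(A)$ ending at $u$. Thus $|\Delta(u)|$ is the infimum of $\|\widetilde\Delta(\gamma)\|$ over all such $\gamma$.

The \emph{exponential length} $\cel(u)$ of $u \in U^0(A)$ is the infimum of $\sum_j \|h_j\|$ over all factorizations $u = e^{ih_1} \cdots e^{ih_l}$ with $h_j \in A$ self-adjoint (\cite{Ringrose}). Clearly $|\Delta(u)| \leq \cel(u)$.

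\subsection{The trace-kernel extension}

Let $J_A$ be the set of elements of $A_\omega$ which have a representing sequence $(x_\nu)$ with $\lim_{\nu \rightarrow \omega} \rk(x_\nu) = 0$. This is an ideal, and it is closed by a diagonal argument. We write
\[
	q \colon A_\omega \rightarrow A^\omega = A_\omega / J_A
\]
for the quotient map. When $QT(A) = T(A)$, this is the usual uniform tracial ultrapower. When $QT(A) = \emptyset$, we have $J_A = A_\omega$ and $A^\omega = 0$, and the statements below about $A^\omega$ hold trivially.

A sequence $(\tau_\nu)$ in $QT(A)$ defines a $2$-quasitrace $(x_\nu) \mapsto \lim_{\nu \rightarrow \omega} \tau_\nu(x_\nu)$ on $A_\omega$. It vanishes on $J_A$, so it descends to $A^\omega$ (\cite{BH}). We call these the \emph{limit quasitraces} on $A^\omega$. They are traces if $QT(A) = T(A)$.

We will show that $A^\omega$ has real rank zero when $A$ is pure. Recall that real rank zero passes to corners and matrix algebras, and implies that self-adjoint elements with finite spectrum are dense in the self-adjoint part (\cite{BP}). It has two further consequences.
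\begin{itemize}
	\item \emph{Interpolation} (\cite{Brown}). If $a$ and $b$ are positive contractions with $ba = a$, there is a projection $r \in \her(b)$ with $ra = a$.
	\item \emph{Riesz decomposition} (\cite{Zhang}). If a projection $r$ is subequivalent to a sum of projections $p_1 \oplus \cdots \oplus p_l$, then $r$ is equivalent to $r_1 \oplus \cdots \oplus r_l$ for some projections $r_j \leq p_j$.
\end{itemize}

\subsection{Stable uniqueness}

We need the stable uniqueness theorem of Dadarlat and Eilers only in the following special case.

\begin{theorem}[{cf.\ \cite[Theorem~3.8]{DE}}]\label{thm:stable}
	Let $I$ be an ideal in a separable, unital $C^*$-algebra $C$. Let $u_0, u_1 \in C$ be unitaries such that $u_0u_1^* \in 1 + I$ and $[u_0u_1^*]_1 = 0 \in K_1(I)$. For each $\epsilon > 0$, there are $N \geq 1$, a diagonal unitary $\Lambda \in M_N(\mathbb C)$, and a unitary $W \in 1 + M_{N+1}(I)$ with
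	\begin{equation}\label{eq:stable}
		\| W(u_0 \oplus \Lambda) - (u_1 \oplus \Lambda)W \| < \epsilon.
	\end{equation}
\end{theorem}

\begin{proof}
	We use \cite[Theorem~3.8]{DE} in the form recorded as \cite[Theorem~2.7]{KES}. Suppose $\phi_0, \phi_1, \psi \colon C(\T) \rightarrow \mathcal M(I \otimes \mathcal K)$ are unital $^*$-homomorphisms, $\phi_0 - \phi_1$ takes values in $I \otimes \mathcal K$, $[\phi_0, \phi_1] = 0 \in KK(C(\T), I)$, and $\psi$ is unitally absorbing. The theorem says that $\phi_0 \oplus \psi$ and $\phi_1 \oplus \psi$ are then asymptotically unitarily equivalent via unitaries in $\mathbb C1 + M_2(I \otimes \mathcal K)$.

	Let $\Lambda_\infty$ be a diagonal unitary on $\ell^2$ whose entries are dense in $\T$. Let $\psi$ send the generator of $C(\T)$ to $\Lambda_\infty$. Then $\psi$ is unitally absorbing by \cite[Theorem~6]{Kasparov}. Let $\phi_j$ send the generator to $u_j \oplus \Lambda_\infty$. There is a path of unitaries $y_t \in 1 + I \otimes \mathcal K$ from $u_0u_1^* \oplus 1$ to $1$. The unitaries $y_t(u_1 \oplus \Lambda_\infty)$ give a homotopy from $\phi_0$ to $\phi_1$ which is constant modulo $I \otimes \mathcal K$, so $[\phi_0, \phi_1] = 0$.

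	We obtain a unitary $W$ which intertwines $u_0 \oplus \Lambda_\infty \oplus \Lambda_\infty$ and $u_1 \oplus \Lambda_\infty \oplus \Lambda_\infty$ up to $\epsilon/2$, and we may take its scalar part to be $1$. After a small perturbation, $W - 1$ lies in a finite matrix corner. The difference in \eqref{eq:stable} belongs to $M_{N+1}(I)$, so it has the same norm over $C$ as over $\mathcal M(I)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

Throughout this section, $A$ is a unital pure $C^*$-algebra. We begin with the perturbation that takes the place of Borel functional calculus. The idea is to rotate a definite fraction of the spectral subspace near $1$, but not so much that a comparable amount of spectrum is rotated onto $1$.

\begin{lemma}\label{lem:thin}
	Let $u \in A$ be a unitary, $0 < \epsilon < 1$, and $\delta > 0$. There is a unitary $v \in A$ with $\|u - v\| \leq 2\epsilon$ and $\mu_{\tau,v}(\T_\epsilon) < \delta$ for all $\tau \in QT(A)$. Moreover, $vc = uc$ for each eigenelement $c$ of $u$ whose eigenvalue lies outside $\T_{2\epsilon}$.
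\end{lemma}

\begin{proof}
	Put $m(u) = \sup_\tau \mu_{\tau,u}(\{1\})$. The functions $\tau \mapsto \mu_{\tau,u}(\T_\sigma)$ are upper semicontinuous on the compact space $QT(A)$, and they decrease to $\mu_{\tau,u}(\{1\})$ as $\sigma \rightarrow 0$. Hence
	\begin{equation}\label{eq:dini}
		\lim_{\sigma \rightarrow 0} \, \sup_\tau \mu_{\tau,u}(\T_\sigma) = m(u).
	\end{equation}

	We first show that an arbitrarily small perturbation reduces $m(u)$ by a factor of $9/10$. Assume $m(u) > 0$, and take $\sigma < \epsilon$ so small that $\mu_{\tau,u}(\T_\sigma) \leq \frac{31}{30}m(u)$ for all $\tau$. Choose $f, g \in C(\T)_+$ such that $\{f > 0\}$ is the interior of $\T_\sigma$, $f(1) = 1$, and $\{g > 0\} = \T \setminus \T_\sigma$. Put $b = f(u)$. By Lemma~\ref{lem:divide}, there are positive contractions $z, w \in \her(b)$ with
	\[
		zw = w, \qquad 3[z] \leq [b], \qquad [(b - 1/2)_+] \leq 4[w].
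	\]
	Set $v = ue^{2i\sigma z}$, so that $\|u - v\| \leq 2\sigma$. An eigenelement $c$ of $u$ with eigenvalue outside $\T_{2\epsilon}$ is orthogonal to $b$, so $vc = uc$.

	Fix $\tau$, and put $s = \mu_{\tau,u}(\{1\})$ and $M = \mu_{\tau,u}(\T_\sigma)$. Then $d_\tau(z) \leq M/3$ and $d_\tau(w) \geq s/4$. Since $[u - v] \leq [z]$, we have $d_\tau(u - 1) \leq d_\tau(v - 1) + d_\tau(z)$, and therefore
	\begin{equation}\label{eq:bound1}
		\mu_{\tau,v}(\{1\}) \leq s + M/3.
	\end{equation}
	For a second estimate, note that $g(u)$ is orthogonal to $\her(b)$. Thus
	\[
		x = (v - 1)(w + g(u)) = (e^{2i\sigma}u - 1)w + (u - 1)g(u).
	\]
	The first term lies in $\her(b)$, and the second is a function of $u$ orthogonal to $b$. The arc $e^{2i\sigma}\T_\sigma$ misses $1$, so $w|e^{2i\sigma}u - 1|^2w \geq \kappa w^2$ for some $\kappa > 0$. It follows that $d_\tau(v - 1) \geq d_\tau(x) \geq d_\tau(w) + 1 - M$, and therefore
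	\begin{equation}\label{eq:bound2}
		\mu_{\tau,v}(\{1\}) \leq M - s/4.
	\end{equation}
	Adding \eqref{eq:bound1} to four times \eqref{eq:bound2} gives $\mu_{\tau,v}(\{1\}) \leq \frac{13}{15}M$. Hence $m(v) \leq \frac{9}{10}m(u)$.

	After finitely many such steps, we reach a unitary $v_0$ with $\|u - v_0\| \leq \epsilon$ and $m(v_0) < \delta$ which agrees with $u$ on the eigenelements in question. By \eqref{eq:dini}, there is $\sigma < \epsilon$ with $\mu_{\tau,v_0}(\T_\sigma) < \delta$ for all $\tau$. Let $\theta$ be a homeomorphism of $\T$ which maps $\T_\sigma$ onto $\T_\epsilon$, is the identity outside $\T_{2\epsilon}$, and moves points by at most $\epsilon$. Then $\theta(v_0)$ is the required unitary.
\end{proof}

The next result says that $A^\omega$ retains the features of a II$_1$ factor that we need.

\begin{proposition}\label{prop:quotient}
	The algebra $A^\omega$ has real rank zero. If $p$ and $r$ are projections in $M_d(A^\omega)$ with $\tau(p) \leq \tau(r)$ for all limit quasitraces $\tau$, then $p$ is Murray--von Neumann subequivalent to $r$.
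\end{proposition}

\begin{proof}
	Let $x \in A^\omega$ be a self-adjoint contraction, represented by self-adjoint contractions $x_\nu \in A$. Apply Lemma~\ref{lem:thin} to $e^{ix_\nu}$ with a small fixed $\epsilon$ and $\delta = 1/\nu$. This gives a unitary $v \in A_\omega$ such that $\|q(v) - e^{ix}\| \leq 2\epsilon$ and $f(v) \in J_A$ whenever $f$ is supported in $\T_\epsilon$. In particular, $1 \notin \spec(q(v))$. So $-i\log q(v)$ is an invertible self-adjoint element, and it tends to $x$ as $\epsilon \rightarrow 0$. This proves that $A^\omega$ has real rank zero.

	For the second claim, use functional calculus to choose sequences of positive contractions $(p_\nu)$ and $(p'_\nu)$ representing $p$, and $(r_\nu)$ and $(r'_\nu)$ representing $r$, with $p'_\nu p_\nu = p_\nu$ and $r'_\nu r_\nu = r_\nu$. By hypothesis,
	\[
		\delta_\nu = \sup_{\tau \in QT(A)} \big(\tau(p'_\nu) - \tau(r_\nu)\big)_+
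	\]
	tends to $0$ along $\omega$. Lemma~\ref{lem:divide}, applied to $1_A$, gives for each $n$ a full positive element $s$ with $1/(n+1) \leq d_\tau(s) \leq 1/n$ for all $\tau$. So there are full $s_\nu \in A_+$ such that $\rk(s_\nu) \rightarrow 0$ along $\omega$ and, for $\omega$-many $\nu$, $d_\tau(s_\nu) > \delta_\nu$ for all $\tau$. For such $\nu$,
	\[
		d_\tau(p_\nu) \leq \tau(p'_\nu) \leq \tau(r_\nu) + \delta_\nu < d_\tau(r_\nu \oplus s_\nu), \qquad \tau \in QT(A).
	\]
	By \eqref{eq:comparison} and \eqref{eq:transport}, there is a $(d+1) \times d$ matrix $x_\nu$ with $x_\nu^*x_\nu = (p_\nu - 1/\nu)_+$ and $x_\nu x_\nu^* \in \her(r_\nu \oplus s_\nu)$. The entries of its last row have rank at most $\rk(s_\nu)$, so they vanish in $A^\omega$. Its first $d$ rows form a matrix $y_\nu$ with $r'_\nu y_\nu = y_\nu$. The element $y \in M_d(A^\omega)$ represented by $(y_\nu)$ therefore satisfies $y^*y = p$ and $ry = y$.
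\end{proof}

This allows us to change the branch of a logarithm by a prescribed $K_0$-class.

\begin{lemma}\label{lem:branch}
	Let $C \subseteq A^\omega$ be a finite-dimensional commutative $C^*$-subalgebra, and let $Q \in C_+$ have spectrum in $\mathbb Z$. Suppose $\xi \in K_0(A^\omega)$ satisfies $0 \leq \tau(\xi) \leq \tau(Q)$ for all limit quasitraces $\tau$. Then there is a self-adjoint $P \in A^\omega$ with spectrum in $\mathbb Z$ which commutes with $C$ and satisfies $0 \leq P \leq Q$ and $[P]_0 = \xi$.
\end{lemma}

\begin{proof}
	Write $\xi$ as a difference of classes of projections. By Proposition~\ref{prop:quotient}, the subtracted projection is subequivalent to the other one, so $\xi = [r]_0$ for a projection $r$. Write $Q = p_1 + \cdots + p_l$ with projections $p_j \in C$. By the same proposition, $r$ is subequivalent to $p_1 \oplus \cdots \oplus p_l$. Hence $\xi = \sum_j [r_j]_0$ for some projections $r_j \leq p_j$.

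	We modify the $r_j$ in turn. Suppose $C_{j-1} = C^*(C, r_1, \ldots, r_{j-1})$ is commutative. Write $p_j$ as a sum of minimal projections of $C_{j-1}$ and apply Riesz decomposition to $r_j \leq p_j$. This replaces $r_j$ by an equivalent subprojection of $p_j$ commuting with $C_{j-1}$. At the end, put $P = \sum_j r_j$.
\end{proof}

We turn to the construction of eigenelements. The main point is to arrange that the spectrum of the unitary is not contained in $\Omega_n$ in any quotient.

\begin{lemma}\label{lem:eigen}
	For each unitary $u \in A$ and $\epsilon > 0$, there is a unitary $v \in A$ with $\|u - v\| < \epsilon$ which has mutually orthogonal eigenelements $c_1, \ldots, c_n$ whose sum is full.
\end{lemma}

\begin{proof}
	Take $n \geq 2$ with $3\pi/n < \epsilon$, and put $\sigma = \pi/(4n)$. Choose $f \in C(\T)_+$ such that $\{f > 0\}$ is the interior of $\T_\sigma$ and $f(1) = 1$. For $\zeta \in \Omega_n$, put $b_\zeta = f(\bar\zeta u)$. Lemma~\ref{lem:divide} gives orthogonal, Cuntz equivalent positive contractions $z_\zeta, z'_\zeta \in \her(b_\zeta)$ and a positive contraction $w_\zeta$ with $z_\zeta w_\zeta = w_\zeta$ and $[(b_\zeta - 1/2)_+] \leq 3[w_\zeta]$. Put $z = \sum_\zeta z_\zeta$ and $y = ue^{2i\sigma z}$.

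	We claim that $y^n - 1$ is full. If not, there is a non-zero quotient of $A$ in which $y^n = 1$. We work in this quotient, keeping the same notation. If $g \in C(\T)$ vanishes on all the arcs $\zeta\T_\sigma$, then $zg(u) = 0$, so $yg(u) = ug(u)$. Iterating gives $(u^n - 1)g(u) = 0$. Hence $\spec(u)$ lies in the union of these disjoint arcs.

	Choose $\zeta$ such that the spectral projection $p$ of $u$ for $\zeta\T_\sigma$ is non-zero. Then $p$ commutes with $z$, and $z_\zeta$ and $z'_\zeta$ lie in the corner determined by $p$. We have $\|yp - \zeta p\| \leq 3\sigma$, which is less than the distance between distinct points of $\Omega_n$. As $y^n = 1$, this forces $yp = \zeta p$. In other words,
	\begin{equation}\label{eq:corner}
		up = \zeta e^{-2i\sigma z_\zeta}p.
	\end{equation}
	The spectrum of $up$ in the corner lies in $\zeta\T_\sigma$, so $\|z_\zeta\| \leq 1/2$. Then $w_\zeta = 0$, hence $\|b_\zeta\| \leq 1/2$, and hence $\zeta \notin \spec(u)$. By \eqref{eq:corner}, $z_\zeta$ is invertible in the corner. But then $z'_\zeta = 0$, and so $z_\zeta = 0$. This contradiction proves the claim.

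	Choose $\delta > 0$ such that $(|y^n - 1| - \delta)_+$ is full. This element is a sum $\sum_{j=1}^n g_j(y)$, where $g_j \geq 0$ is supported in a closed arc inside the $j$th component of $\T \setminus \Omega_n$. Let $\theta \colon \T \rightarrow \T$ be continuous, constant on each of these closed arcs, and move points by at most $2\pi/n$. Take $v = \theta(y)$ and $c_j = g_j(y)$.
\end{proof}

The last ingredient is the following version of \cite[Lemma~3.1]{KES}, in which the extra direct summand has disappeared.

\begin{lemma}\label{lem:unique}
	Let $n \geq 2$ and let $u_0, u_1 \in A_\omega$ be unitaries with $u_0u_1^* \in 1 + J_A$ and $[u_0u_1^*]_1 = 0 \in K_1(J_A)$. Suppose that for each $\zeta \in \Omega_n$, there is a full element $f_\zeta \in A_+$ with $u_0f_\zeta = u_1f_\zeta = \zeta f_\zeta$. Then there is a unitary $Z \in A_\omega$ with $\|Zu_0Z^* - u_1\| < 13/n$.
\end{lemma}

\begin{proof}
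	Let
	\[
		B = \{x \in J_A : xf_\zeta = f_\zeta x = 0 \text{ for all } \zeta \in \Omega_n \setminus \{1\}\}.
	\]
	This hereditary subalgebra of $J_A$ contains $u_0 - u_1$ and is invariant under left and right multiplication by $u_0^{\pm1}$ and $u_1^{\pm1}$. It also contains $f_1J_Af_1$, and so it is full in $J_A$. The inclusion of a full hereditary subalgebra induces an isomorphism in $K$-theory (see \cite{Exel} for the non-separable case). Thus $[u_0u_1^*]_1 = 0 \in K_1(B)$.

	Let $C$ be the separable $C^*$-algebra generated by $u_0$, $u_1$, and the elements of $B$ occurring as entries in a null-homotopy of $u_0u_1^*$. Then $I = B \cap C$ is an ideal in $C$ to which Theorem~\ref{thm:stable} applies. Move each diagonal entry of the resulting matrix $\Lambda$ to a nearest point of $\Omega_n \setminus \{1\}$, a distance of at most $2\pi/n$. Since $4\pi < 13$, we obtain $\Lambda = \operatorname{diag}(\lambda_1, \ldots, \lambda_N)$ with $\lambda_l \in \Omega_n \setminus \{1\}$ and a unitary $W \in 1 + M_{N+1}(I)$ such that
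	\begin{equation}\label{eq:rounded}
		\|WU_0 - U_1W\| < 13/n, \qquad \text{where } U_j = u_j \oplus \Lambda.
	\end{equation}

	Let $b$ be a strictly positive element of $I$. Represent it by positive elements $b_\nu$ with $\rk(b_\nu) \rightarrow 0$ along $\omega$. Fix $\zeta \neq 1$ and choose $\delta > 0$ such that $(f_\zeta - \delta)_+$ is full. By \eqref{eq:comparison}, $N[b_\nu] \leq [(f_\zeta - \delta)_+]$ for $\omega$-many $\nu$. Applying \eqref{eq:transport} with $\epsilon = 1/\nu$ produces $x_{\zeta,1}, \ldots, x_{\zeta,N} \in A_\omega$ with
	\[
		x_{\zeta,l}^*x_{\zeta,l'} = \delta_{l,l'}b \quad \text{and} \quad \min(f_\zeta/\delta, 1)\,x_{\zeta,l} = x_{\zeta,l}.
	\]
	Put $x_0 = b^{1/2}$ and $x_l = x_{\lambda_l,l}$ for $1 \leq l \leq N$. The $f_\zeta$ with $\zeta \neq 1$ are orthogonal to each other and to $b$. Hence $x_l^*x_{l'} = \delta_{l,l'}b$ for $0 \leq l, l' \leq N$. Also, $u_jx_l = \lambda_lx_l$ for $l \geq 1$.

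	Let $V$ be the polar part of the row $(x_0, \ldots, x_N)$, with entries in $(A_\omega)^{**}$. Then $y \mapsto VyV^*$ is a $^*$-homomorphism $M_{N+1}(I) \rightarrow A_\omega$. The first entry of $V$ is the support projection of the ideal $I$, which commutes with $u_0$ and $u_1$. Therefore
	\[
		u_jV = VU_j, \qquad V^*u_j = U_jV^*, \qquad u_0 - u_1 = V(U_0 - U_1)V^*.
	\]
	The element $Z = 1 + V(W - 1)V^*$ is a unitary in $A_\omega$, and these relations give
	\[
		Zu_0 - u_1Z = V(WU_0 - U_1W)V^*.
	\]
	The result follows from \eqref{eq:rounded}.
\end{proof}

We can now prove Theorem~\ref{thm:main}. We first reserve a family of eigenelements of very small rank, on which $h$ and $k$ will be prescribed scalars. On the complement we find a suitable logarithm of $u$ in $A^\omega$ and share it between $h$ and $k$. Lemma~\ref{lem:unique} then corrects the error in $J_A$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
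	We prove the two parts together, with $k = 0$ in (2). Fix an integer $n \geq 2$. It suffices to obtain the approximation, and the bounds on $\|h\|$, with an error of $O(1/n)$, where the implied constant is absolute. Indeed, rescaling $h$ to reduce its norm by $t$ changes $e^{ih}$ by at most $t$. We may also perturb $u$ by $1/n$, since this changes $|\Delta(u)|$ by at most $2/n$.

	\emph{Step 1: eigenelements.} In (1), Lemma~\ref{lem:eigen} lets us assume that $u$ has finitely many mutually orthogonal eigenelements $c_j$, with eigenvalues $\lambda_j$, whose sum is full.

	In (2), if $\spec(u) \neq \T$, then $u = e^{ih}$ with $\|h\| \leq 2\pi$ by functional calculus. So suppose $\spec(u) = \T$. Replace $u$ by $\theta(u)$, where $\theta \colon \T \rightarrow \T$ is continuous, moves points by at most $1/n$, and equals $\zeta$ near each $\zeta \in \Omega_n$. Then for each $\zeta \in \Omega_n$, $u$ has an eigenelement $c_\zeta$ of norm one with eigenvalue $\zeta$. It is full since $A$ is simple.

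	Choose $\gamma \in \widetilde U(A)$ ending at $u$, and fix $0 < \delta < 1/n$. If $QT(A) = T(A)$, put $R = |\Delta(u)| + 1/n$, and require in addition that $\|\widetilde\Delta(\gamma)\| \leq R$ and $(R + 9)\delta \leq 1/n$. If we are in (2) and $A$ has a unique quasitrace $\tau$, require that $3\delta \leq \tau(c_1)$.

	We claim that there are finitely many mutually orthogonal positive contractions $e_s \in A$ and numbers $\alpha_s, \beta_s \in [-\pi, \pi]$, with all $\beta_s = 0$ in (2), such that
	\begin{enumerate}
		\item[(a)] $ue_s = e^{i(\alpha_s + \beta_s)}e_s$ for all $s$,
		\item[(b)] $\rk(\sum_s e_s) < \delta$, and
		\item[(c)] $\sum\{e_s : e^{i\alpha_s} = \zeta\}$ is full for each $\zeta \in \Omega_n$.
	\end{enumerate}
	In (1), choose $\kappa > 0$ with $\sum_j (c_j - \kappa)_+$ full. Apply Lemma~\ref{lem:divide} to each $c_j$, with tolerance $\kappa$ and more than $n/\delta$ pieces. Keep $n$ of the pieces and label them $e_{j,\zeta}$, $\zeta \in \Omega_n$. Each of them generates an ideal containing $(c_j - \kappa)_+$. Choose the numbers so that $e^{i\alpha_{j,\zeta}} = \zeta$ and $e^{i\beta_{j,\zeta}} = \lambda_j\bar\zeta$. In (2), divide each $c_\zeta$ in the same way, keep one non-zero piece $e_\zeta$, and take $e^{i\alpha_\zeta} = \zeta$. This proves the claim.

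	Choose $\kappa' > 0$ such that (c) remains true for $f_s = (e_s - 2\kappa')_+$. Put $g_s = \min((e_s - \kappa')_+/\kappa', 1)$, so that $g_sf_s = f_s$. By Proposition~\ref{prop:quotient} and interpolation, there are projections $r_s \in \her(q(e_s))$ with $r_sq(g_s) = q(g_s)$. Put $p = 1 - \sum_s r_s$. Then $q(u)r_s = e^{i(\alpha_s + \beta_s)}r_s$, so $q(u)$ commutes with $p$. By (b), $\tau(1 - p) < \delta$ for every limit quasitrace $\tau$.

	\emph{Step 2: a logarithm in $A^\omega$.} Pick $\lambda \in \T$ different from all the eigenvalues in (a). Apply Lemma~\ref{lem:thin} to $\bar\lambda u$, with a small fixed first parameter and second parameter $1/\nu$. This gives a unitary $v \in A_\omega$, as close to $u$ as we like, with $ve_s = ue_s$ for all $s$ and $\lambda \notin \spec(q(v))$. Then $q(v)p$ is an exponential in the real rank zero algebra $pA^\omega p$. It follows that
	\[
		q(u)p = e^{i\bar y}w,
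	\]
	where $w$ is a unitary of $pA^\omega p$ with finite spectrum and $\bar y \in pA^\omega p$ is self-adjoint with norm as small as we like. We take $\|\bar y\| < \delta$.

	Put $a_0 = \sum_s (\alpha_s + \beta_s)r_s$. For self-adjoint $a \in pA^\omega p$ with $e^{ia}p = w$, we have $q(u) = e^{i\bar y}e^{i(a_0 + a)}$. So there is $\xi(a) \in K_0(A^\omega)$ with
	\begin{equation}\label{eq:xi}
		q(\gamma) = \xi(a)\Exp(\bar y)\Exp(a_0 + a).
	\end{equation}
	If $P \in pA^\omega p$ is self-adjoint, has spectrum in $\mathbb Z$, and commutes with $a$, then
	\begin{equation}\label{eq:shift}
		\xi(a + 2\pi P) = \xi(a) - [P]_0.
	\end{equation}
	For $\rho \geq 2\pi$, let $a^-$ and $a^+$ be the logarithms of $w$ in $pA^\omega p$ with spectra in $[-\rho, 2\pi - \rho)$ and $(\rho - 2\pi, \rho]$, respectively. Then $Q = (a^+ - a^-)/(2\pi)$ is positive with spectrum in $\mathbb Z$, and $\xi(a^-) - \xi(a^+) = [Q]_0$. We want to choose $\rho$ such that
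	\begin{equation}\label{eq:window}
		\tau(\xi(a^+)) \leq 0 \leq \tau(\xi(a^-)) \quad \text{for all limit quasitraces } \tau.
	\end{equation}

	In general, \eqref{eq:window} holds for large $\rho$. Indeed, by \eqref{eq:shift}, increasing $\rho$ by $2\pi$ lowers $\tau(\xi(a^+))$ and raises $\tau(\xi(a^-))$ by $\tau(p) \geq 1/2$, and each $K_0$-class is bounded as a function of $\tau$.

	If $QT(A) = T(A)$, take $\rho = 2\pi + R + 1/n$. Applying $\widetilde\Delta$ to \eqref{eq:xi} gives
	\[
		\big|2\pi\tau(\xi(a^\pm)) + \tau(a^\pm)\big| \leq R + |\tau(\bar y)| + |\tau(a_0)| \leq R + (1 + 2\pi)\delta.
	\]
	On the other hand, $\pm\tau(a^\pm) \geq (R + 1/n)(1 - \delta) \geq R + (1 + 2\pi)\delta$ by the choice of $\delta$. So \eqref{eq:window} holds.

	If we are in (2) and $A$ has a unique quasitrace, then there is just one limit quasitrace $\tau$, and we take $\rho = 2\pi + 1/n$. Now $Q = p + \chi$, where $\chi$ is the spectral projection of $w$ for $\T_{1/n}$. Let $\phi \colon \T \rightarrow [0,1]$ be continuous and supported in $\T_{1/n}$, with $\phi(1) = 1$. Then $\phi(u) \geq c_1$ and $\phi(e^{-i\bar y}q(u)) \leq \chi + 1 - p$. We may assume that $\bar y$ was chosen so small that $\phi(e^{-i\bar y}q(u))$ is within $\delta$ of $\phi(q(u))$. Then $\tau(\chi) \geq \tau(c_1) - 2\delta \geq \delta$, and so $\tau(Q) \geq 1$. Hence there is an integer $l$ with $\tau(\xi(a^+)) \leq l \leq \tau(\xi(a^-))$. Replacing $\gamma$ by $\Exp(-2\pi l)\gamma$ gives \eqref{eq:window}.

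	In each case, \eqref{eq:window} says that $0 \leq \tau(\xi(a^-)) \leq \tau(Q)$. By Lemma~\ref{lem:branch}, there is $P$ with spectrum in $\mathbb Z$ which commutes with $w$ and satisfies $0 \leq P \leq Q$ and $[P]_0 = \xi(a^-)$. Put $a = a^- + 2\pi P$. Then $a^- \leq a \leq a^+$, so $\|a\| \leq \rho$. By \eqref{eq:shift}, $\xi(a) = 0$.

	\emph{Step 3: lifting.} Let $t = \pi/\rho$ in (1) and $t = 0$ in (2). Put
	\[
		\bar h = \sum_s \alpha_sr_s + (1 - t)a \quad \text{and} \quad \bar k = \sum_s \beta_sr_s + ta.
	\]
	These elements commute, their sum is $a_0 + a$, and $\|\bar h\| \leq (1 - t)\rho$ and $\|\bar k\| \leq \pi$. By \eqref{eq:xi},
	\begin{equation}\label{eq:factor}
		q(\gamma) = \Exp(\bar y)\Exp(\bar h)\Exp(\bar k).
	\end{equation}
	Let $h'$ be a self-adjoint lift of $\bar h$ of the same norm, let $g = \sum_s g_s$, and put
	\[
		h = \sum_s \alpha_sg_s + (1 - g)^{1/2}h'(1 - g)^{1/2} \in A_\omega.
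	\]
	Since $\bar hq(g_s) = \alpha_sq(g_s)$, we have $q(h) = \bar h$. Also, $hf_s = \alpha_sf_s$, and $\|h\| \leq (1 - t)\rho$ because $(1 - t)\rho \geq \pi$. In the same way, lift $\bar k$ and $\bar y$ to self-adjoint elements $k$ and $y$ with $kf_s = \beta_sf_s$, $yf_s = 0$, $\|k\| \leq \pi$, and $\|y\| < \delta$. In (2), take $k = 0$.

	Set $u_0 = e^{-iy}ue^{-ik}$ and $u_1 = e^{ih}$. Then $u_0f_s = u_1f_s = e^{i\alpha_s}f_s$ for all $s$. The unitary $u_0u_1^*$ is the endpoint of $\Exp(-y)\gamma\Exp(-k)\Exp(-h)$, whose image under $q$ is trivial by \eqref{eq:factor}. By Lemma~\ref{lem:lift}, $u_0u_1^*$ lies in $1 + J_A$ and has trivial class in $K_1(J_A)$. In view of (c), Lemma~\ref{lem:unique} applies. It gives a unitary $Z \in A_\omega$ with
	\[
		\|u - e^{iZ^*hZ}e^{ik}\| < 13/n + \delta < 14/n.
	\]
	Represent $Z^*hZ$ and $k$ by sequences of self-adjoint elements with the same norm bounds, and choose a suitable term. The bound on the first exponent is $\rho - \pi$ in (1) and $\rho$ in (2), as required.
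\end{proof}

\begin{corollary}\label{cor:bijective}
	If $A$ is a unital pure $C^*$-algebra, the natural map $U(A)/U^0(A) \rightarrow K_1(A)$ is an isomorphism, and every element of $U^0(A)$ is a product of three exponentials. If all quasitraces on $A$ are traces, then
	\[
		|\Delta(u)| \leq \cel(u) \leq |\Delta(u)| + 2\pi, \qquad u \in U^0(A).
	\]
\end{corollary}

\begin{proof}
	Everything except surjectivity follows from Theorem~\ref{thm:main}(1), as a unitary near $1$ has a small logarithm. For surjectivity, let $u \in M_d(A)$ be a unitary. Apply Lemma~\ref{lem:thin} in $M_d(A)$ with $\epsilon = 1/2$ and $\delta = 1/d$ to obtain a unitary $v$ homotopic to $u$. Choose $f \in C(\T)_+$ which vanishes off $\T_{1/2}$ and equals $1$ on $\T_{1/4}$. Then $d_\tau(f(v)) < 1 = d_\tau(1_A)$ for all $\tau \in QT(A)$. By \eqref{eq:comparison} and \eqref{eq:transport}, there is a $1 \times d$ matrix $x$ with $x^*x = (f(v) - 1/2)_+$. Let $s$ be its polar part.

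	Let $\theta \colon \T \rightarrow \T$ have degree one and equal $1$ off $\T_{1/4}$. Then $\theta(v)$ is homotopic to $v$, and $y = \theta(v) - 1$ lies in $\her(x^*x)$. With
	\[
		s_t = \begin{pmatrix} (\cos t)s^*s \\ (\sin t)s \end{pmatrix}, \qquad 0 \leq t \leq \pi/2,
	\]
	the unitaries $1 + s_tys_t^* \in M_{d+1}(A)$ join $\theta(v) \oplus 1$ to $1_d \oplus (1 + sys^*)$. So the unitary $1 + sys^* \in A$ has class $[u]_1$.
\end{proof}

\begin{remark}\label{rem:sharp}
	The following example shows that the bounds are sharp (cf.\ \cite{Phillips02}). The algebra $A = C(\T, \mathcal O_2)$ is pure, has no quasitraces, and has $K_1(A) = 0$. Let $u(z) = z1$.

	If $\|u - e^{ih}\| < 2$, then $m(z) = \max\spec(h(z))$ is a continuous real function with $|z - e^{im(z)}| < 2$ for all $z$. This contradicts the invariance of the winding number. So two exponentials are needed in Theorem~\ref{thm:main}(1).

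	If $\cel(u) < 2\pi$, then $u = v_1v_2$ with $\cel(v_j) < \pi$, so $-1 \notin \spec(v_j)$. Thus $\spec(v_2(z)^*)$ omits both $-1$ and $-\bar z$. For $0 < t < 2\pi$, consider the spectral projection of $v_2(e^{it})^*$ for the arc $\{-e^{-is} : 0 < s < t\}$. It is norm continuous in $t$, equals $0$ for $t$ near $0$, and equals $1$ for $t$ near $2\pi$. This is impossible, so $\cel(u) = 2\pi$. The constant $2\pi$ is also optimal among simple algebras, already for $\mathcal Z$ (\cite{LLV}).

	We do not know whether every element of $U^0(A)$ is exactly a product of two exponentials when $A$ is pure but not simple.
\end{remark}

\section{Proof of Theorem~\ref{thm:tarski}}\label{sec:tarski}

Since the number of exponentials in Corollary~\ref{cor:bijective} does not depend on the algebra, we can now compute the $K_1$-group of products. For a family $(A_\nu)_{\nu \in \Sigma}$ of $C^*$-algebras, indexed by any set, the coordinate projections induce a homomorphism
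\[
	\eta \colon K_1\Big(\prod_\nu A_\nu\Big) \rightarrow \prod_\nu K_1(A_\nu).
\]

\begin{theorem}\label{thm:product}
	If the $A_\nu$ are unital and pure, then $\eta$ is surjective and its kernel is divisible. If all quasitraces on each $A_\nu$ are traces, the determinant induces an isomorphism
	\[
		\ker\eta \cong \prod_\nu G(A_\nu) \Big/ \Big\{(g_\nu) : \sup_\nu |g_\nu| < \infty\Big\}.
	\]
\end{theorem}

\begin{proof}
	By Corollary~\ref{cor:bijective}, each class in $K_1(A_\nu)$ is represented by a unitary in $A_\nu$. Hence $\eta$ is surjective.

	An element of $\ker\eta$ is represented by a family $u = (u_\nu)$ of unitaries $u_\nu \in M_d(A_\nu)$ with $[u_\nu]_1 = 0$. By Corollary~\ref{cor:bijective} for $M_d(A_\nu)$, $u$ is a product of three unitaries of the form $(e^{ih_\nu})_\nu$, where the family $(h_\nu)$ may be unbounded. Each of these is the $m$th power of $(e^{ih_\nu/m})_\nu$, whose class lies in $\ker\eta$. So $\ker\eta$ is divisible.

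	Now assume that quasitraces are traces, and send $[u]_1 \in \ker\eta$ to the class of $(\Delta(u_\nu))_\nu$. If $[u]_1 = 0$, some amplification of $u$ is a finite product of exponentials of bounded families, so $|\Delta(u_\nu)|$ is bounded. The map is therefore a well-defined homomorphism. It is surjective because every element of $\Aff T(A_\nu)$ has the form $\tau \mapsto \tau(h)$ for some self-adjoint $h \in A_\nu$ (\cite{CP}).

	For injectivity, suppose $|\Delta(u_\nu)|$ is bounded. Regarding $u_\nu$ as a unitary of the algebra $M_d(A_\nu)$, with its normalized traces, only divides this quantity by $d$. Theorem~\ref{thm:main}(1) gives bounded self-adjoint families $h = (h_\nu)$ and $k = (k_\nu)$ with $\|u - e^{ih}e^{ik}\| \leq 1$. Hence $[u]_1 = 0$.
\end{proof}

\begin{corollary}\label{cor:ultraproduct}
	Let $(A_\nu)_{\nu \in \Sigma}$ be unital pure $C^*$-algebras, and let $\omega$ be an ultrafilter on $\Sigma$. The map
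	\[
		\bar\eta \colon K_1\Big(\prod_\omega A_\nu\Big) \rightarrow \prod_\omega K_1(A_\nu)
	\]
	induced by $\eta$ is surjective and has divisible kernel. If all quasitraces on each $A_\nu$ are traces, then
	\[
		\ker\bar\eta \cong \prod_\nu G(A_\nu) \Big/ \Big\{(g_\nu) : \lim_{\nu \rightarrow \omega} |g_\nu| < \infty\Big\}.
	\]
\end{corollary}

\begin{proof}
	The ultraproduct is the direct limit of the products $\prod_{\nu \in S} A_\nu$ as $S$ decreases through $\omega$, and the same holds for abelian groups. The map $\bar\eta$ is the limit of the corresponding maps $\eta$. The result follows from Theorem~\ref{thm:product}, since $K_1$ commutes with direct limits, and direct limits of abelian groups preserve exactness and divisibility.
\end{proof}

\begin{remark}
	Suppose $A$ is unital and pure, its quasitraces are traces, and $\omega$ is a free ultrafilter on $\mathbb N$. Then the map \eqref{eq:bareta} is an isomorphism if and only if $G(A)$ is bounded. If $A$ has a unique trace, then $|g| \leq \pi$ for all $g \in G(A)$, which is the situation of \cite{KES}. For $A = C([0,1]) \otimes \mathcal Z$, the group $G(A) = C([0,1], \mathbb R)/2\pi\mathbb Z$ is unbounded. Thus $K_1(A) = 0$ but $K_1(A_\omega) \neq 0$, although $A$ and $A_\omega$ are elementarily equivalent. This is the reason for reducing modulo $m$ in Theorem~\ref{thm:tarski}.
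\end{remark}

It remains to observe that a divisible kernel is invisible modulo $m$.

\begin{proof}[Proof of Theorem~\ref{thm:tarski}]
	Suppose first that $A$ and $B$ are elementarily equivalent. By the Keisler--Shelah theorem, $A_\omega \cong B_\omega$ for an ultrafilter $\omega$ on some set. By Corollary~\ref{cor:ultraproduct}, $\bar\eta$ is surjective and its kernel is contained in $mK_1(A_\omega)$. Hence
	\[
		K_1(A_\omega)/mK_1(A_\omega) \cong K_1(A)_\omega/mK_1(A)_\omega \cong \big(K_1(A)/mK_1(A)\big)_\omega,
	\]
	and likewise for $B$. So $K_1(A)/mK_1(A)$ and $K_1(B)/mK_1(B)$ have isomorphic ultrapowers, and are elementarily equivalent.

	Next suppose that $U(A)$ and $U(B)$ are elementarily equivalent groups. Let $N_m \subseteq U(A)$ be the set of products of four $m$th powers. If $[u]_1 \in mK_1(A)$, Corollary~\ref{cor:bijective} writes $u$ as an $m$th power times three exponentials. Exponentials are $m$th powers, so $u \in N_m$. The converse is clear. Thus $N_m$ is the kernel of the surjection $U(A) \rightarrow K_1(A)/mK_1(A)$. It is defined by a formula in the language of groups which does not depend on $A$. Each first-order sentence about $K_1(A)/mK_1(A)$ therefore translates into one about $U(A)$, by the same translation as for $B$, and the conclusion follows.

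	Finally, if $K_1(A)$ and $K_1(B)$ are finitely generated, these quotients are finite, and elementarily equivalent finite groups are isomorphic. A finitely generated abelian group $H$ is determined up to isomorphism by the groups $H/mH$, $m \geq 1$. So $K_1(A) \cong K_1(B)$.
\end{proof}

\end{document}
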